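\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\smallskip\par\noindent{\em Proof: }}

\title{Wiener's Tauberian theorem\\ in quasianalytic Beurling algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe all closed ideals without common zeros in the convolution algebra
$L^1(\R,e^{\phi})$, where $\phi$ is an arbitrary even quasianalytic
logarithmic weight of sublinear growth that is concave on the half-line.
These ideals are determined by two numbers, which measure the decay of the
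Fourier transform at $\pm\infty$. This gives a necessary and sufficient
condition for completeness of translates, and a spectral synthesis theorem.

We also show that concavity cannot be replaced by monotonicity: for some
increasing weights, a function with Fourier transform of modulus comparable to
$(1+\lambda^2)^{-1}$ may have incomplete translates.
\end{abstract}

\section{Main results}

Let $\phi$ be a non-negative function on $\R$, and let $w=e^\phi$. The
{\em Beurling algebra} $A=A_\phi$ consists of the measurable functions with
$$
\|f\|=\int_\R |f(x)|\,w(x)\,dx<\infty\,,
$$
the product being convolution. We consider {\em logarithmic weights} $\phi$
such that
{\em
\smallskip\par\noindent (i) $\phi$ is continuous, even, non-decreasing on
$[0,\infty)$, $\phi(0)=0$, and $\phi(x+t)\le\phi(x)+\phi(t)$;
\smallskip\par\noindent (ii) $\phi(t)=o(t)$ as $t\to\infty$;
\smallskip\par\noindent (iii)
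$$
\int_1^\infty\frac{\phi(t)}{t^2}\,dt=\infty\,;
$$
\par\noindent (iv) $\phi$ is concave on $[0,\infty)$.
}

\smallskip\noindent
All four conditions are in force everywhere except in Theorem~\ref{T2} and its
proof. By (i) and (ii), $A$ is a Banach algebra, its closed ideals are its
closed translation invariant subspaces, and its characters are the values of
the Fourier transform
$$
\hat f(\lambda)=\int_\R f(x)e^{i\lambda x}\,dx\,,\qquad\lambda\in\R\,.
$$
The {\em hull} $Z(I)$ of an ideal $I$ is the set of common real zeros of the
functions $\hat f$, $f\in I$. The problem behind Wiener's Tauberian theorem is:
\begin{itemize}
\item[$\bullet$] {\em which closed ideals of $A$ have empty hull?}
\end{itemize}

For $\phi=0$ there is no such ideal except $A$ (Wiener \cite{Wiener}), and
the same is true whenever the integral in (iii) converges (Beurling
\cite{Beurling}). In the quasianalytic case (iii), proper ideals with empty
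hull exist. They are called {\em primary ideals at infinity}, and were
constructed in increasing generality by Nyman \cite{Nyman}, Vretblad
\cite{Vretblad} and Domar \cite{Domar81}, \cite{Domar83}.

The difficulty is to find all of them. Korenblum \cite{Korenblum} did this for
$\phi(x)=a|x|$, when the Fourier transforms are analytic in a strip, and
Hedenmalm \cite{Hedenmalm} treated more general weights of exponential growth.
For quasianalytic weights the closest result is due to Borichev
\cite{Borichev}, who obtained a two-parameter description in Fr\'echet algebras
of Beurling type with regular weights; see also Borichev and Hedenmalm
\cite{BH} for the half-line. We are not aware of an earlier description for the
Banach algebras $A_\phi$ with (ii) and (iii).

The answer involves the non-vanishing analytic function
\begin{equation}\label{W}
W(z)=\exp\left\{\frac{1+z^2}{\pi i}\int_\R
\frac{\phi(t)\,dt}{(t-z)(1+t^2)}\right\},\qquad z\in\C_+\,,
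\end{equation}
which has boundary modulus $w$, and the Legendre transform
\begin{equation}\label{Q}
Q(\lambda)=\sup_{y>0}\,\bigl[\log|W(iy)|+\lambda y\bigr]\,,\qquad\lambda\in\R\,.
\end{equation}
For non-quasianalytic weights, Matsaev and Sodin \cite{MS} showed that a
Legendre transform of this kind governs both the depth of zero of Fourier
transforms and the exact Levinson--Sj\"oberg majorant. They also pointed to
primary ideals as a possible quasianalytic application. For real $\alpha$, put
$$
I^\pm_\alpha=\Bigl\{f\in A:\ \sup_{\lambda\in\R}\,
|\hat f(\pm\lambda)|\,e^{Q(\lambda+\alpha)}<\infty\Bigr\}.
$$
Put also $I^\pm_{-\infty}=A$ and $I_{\alpha,\beta}=I^+_\alpha\cap I^-_\beta$.

\begin{thm}\label{T1}
Let $\phi$ satisfy conditions (i)--(iv). Then the closed ideals of $A$ with
empty hull are exactly the sets
$$
I_{\alpha,\beta}\,,\qquad \alpha,\beta\in[-\infty,\infty)\,.
$$
Different pairs $(\alpha,\beta)$ give different ideals.
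\end{thm}

No smoothness of $\phi$ and no regularity of its growth are required. For
instance, $\phi$ may be almost linear on some long intervals and almost
constant on others.

\medskip
A weight satisfying (i) lies between a concave function and one half of it. So
it is natural to ask:
\begin{itemize}
\item[$\bullet$] {\em does the size of $\hat f$ still decide the completeness
of translates when condition (iv) is dropped?}
\end{itemize}
It does not, however fast the weight grows.

\begin{thm}\label{T2}
Let $\psi(t)=o(t)$ as $t\to\infty$. There exist a function $\phi$ satisfying
(i)--(iii), with $\phi(t)\ge\psi(t)$ for large $t$, and a function
$f\in A_\phi$ such that
$$
\frac12\le(\lambda^2+4)\,|\hat f(\lambda)|\le\frac32\,,\qquad\lambda\in\R\,,
$$
but the translates of $f$ are not complete in $A_\phi$.
\end{thm}

For comparison, the function with Fourier transform $(\lambda^2+4)^{-1}$ has
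complete translates whenever (i) and (ii) hold.

\medskip
The proof of Theorem~\ref{T1} uses the resolvent method of Carleman
\cite{Carleman} and Domar \cite{Domar75}. As in the theory of asymptotically
holomorphic functions \cite{Dynkin}, \cite{BH}, a truncated Fourier integral
replaces the missing analytic continuation of $\hat f$. The obstacle in the
Banach setting is that division by $\lambda-\mu$ is unbounded in $A$. We show
that the loss depends only on $\im\mu$, and that its square root is integrable
(Lemma~\ref{Lkey}). A single vertical line on which the truncated transform isnot too small then suffices to bound the resolvent. The outcome
(Lemma~\ref{Ldual}) is an inequality between the decay of $\hat f$ and the
growth of the resolvent, a quasianalytic counterpart of the duality between the
two problems of \cite{MS}. The weights of Theorem~\ref{T2} have ``invisible
spectrum'', in the spirit of Nikolski \cite{Nikolski}, at infinitely many
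scales.

\section{Some applications}

\subsection{The Tauberian theorem}
We start with the classical question:
\begin{itemize}
\item[$\bullet$] {\em when do the translates of a given family span $A$?}
\end{itemize}

\begin{thm}\label{T3}
The translates of a family $\mathcal F\subset A$ are complete in $A$ if and only
if
\par\noindent (a) the functions $\hat f$, $f\in\mathcal F$, have no common real
zero, and
\par\noindent (b) for each $\alpha\in\R$ and each choice of the sign, there is
$f\in\mathcal F$ with
$$
\limsup_{\lambda\to+\infty}\,|\hat f(\pm\lambda)|\,e^{Q(\lambda+\alpha)}=\infty\,.
$$
Suppose that (a) and (b) hold, and let $g=O(w)$ be measurable. If
$(f*g)(x)=o(w(x))$ as $x\to+\infty$ for all $f\in\mathcal F$, then the same is
true for all $f\in A$.
\end{thm}

\pf The closed span of the translates is a closed ideal. Condition (a) says
that its hull is empty, and (b) says that it lies in no $I^\pm_\alpha$ with real
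$\alpha$. So the first assertion follows from Theorem~\ref{T1}. For the second,
note that the functions $f$ with $f*g=o(w)$ form a closed translation invariant
subspace. $\Box$

\medskip
For example, let $\phi(t)=|t|/\log(e+|t|)$. Then
$\log|W(iy)|=-\frac2\pi y\log\log y+O(y)$, whence
$\log\log Q(\lambda)=\frac\pi2\lambda+O(1)$. Thus the translates of $f$ are
complete if and only if $\hat f$ has no real zeros and there is no constant $C$
for which $\hat f(\lambda)$ or $\hat f(-\lambda)$ is
$$
O\Bigl(\exp\bigl\{-\exp\exp\bigl(\tfrac\pi2\lambda-C\bigr)\bigr\}\Bigr),
\qquad\lambda\to+\infty\,.
$$

\subsection{Spectral synthesis}
Now we allow common zeros, and ask:
\begin{itemize}
\item[$\bullet$] {\em to what extent is a closed ideal determined by its zeros
and by the decay at infinity?}
\end{itemize}
In this subsection we assume that $\phi(t)/\log t\to\infty$, so that the
Fourier transforms are $C^\infty$-functions. The {\em divisor} $d(\lambda)$ of a
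closed ideal $I$ is the least order of vanishing at $\lambda$ of the functions
$\hat f$, $f\in I$. We assume that $d$ is finite everywhere. If $\phi(e^\tau)$
is convex, both assumptions hold for every $I\ne\{0\}$, by (iii) and the
Denjoy--Carleman theorem.

Let $I(d)$ be the ideal of all $f\in A$ such that $\hat f$ vanishes at each
$\lambda$ to order at least $d(\lambda)$. The {\em indices} of $I$ are the
largest $\alpha,\beta\in[-\infty,\infty)$ with $I\subset I_{\alpha,\beta}$; they
exist by Corollary~\ref{Cstd}. The following local statement is proved in
Section~4.5.

\begin{lemma}\label{Lloc}
For every $f_1\in I(d)$, the closed ideal $\{h\in A:\ h*f_1\in I\}$ has empty
hull.
\end{lemma}

\begin{thm}\label{T4}
Let $I$ be a closed ideal with finite divisor $d$ and indices $\alpha,\beta$.
Then
$$
I(d)*I_{\alpha,\beta}\subset I\subset I(d)\cap I_{\alpha,\beta}\,.
$$
If both indices of $I(d)$ equal $-\infty$, then $I=I(d)\cap I_{\alpha,\beta}$.
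In particular, this holds when $Z(I)$ is finite, and $I=I(d)$ when
$\alpha=\beta=-\infty$.
\end{thm}

\pf Let $f_1\in I(d)$. By Lemma~\ref{Lloc} and Theorem~\ref{T1}, the ideal
$\{h:\ h*f_1\in I\}$ equals some $I_{\gamma,\delta}$. It contains $I$, so
$\gamma\le\alpha$ and $\delta\le\beta$. Hence it contains $I_{\alpha,\beta}$.
This proves the first inclusion, and the second one is obvious.

If both indices of $I(d)$ are $-\infty$, then $I(d)+I_{\alpha,\beta}$ is dense
in $A$ by Theorem~\ref{T1}. For $f\in I(d)\cap I_{\alpha,\beta}$ the first
inclusion now gives $f*A\subset I$, and so $f\in I$. Finally, if $Z(I)$ is
finite, then $I(d)$ contains a non-zero function with rational Fourier
transform, and its indices are $-\infty$. $\Box$

\medskip
By duality, if a family $\mathcal F$ has a finite divisor and satisfies (b), then
every solution $g=O(w)$ of the system $f*g=0$, $f\in\mathcal F$, lies in the
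weak-$*$ closed span of its exponential polynomial solutions. We do not know
whether $I=I(d)\cap I_{\alpha,\beta}$ when the zeros are so dense that they
alone force a finite index.

\section{Preliminaries}

We write $\tau_tf(x)=f(x-t)$, so that $\|\tau_tf\|\le w(t)\|f\|$. For $s>0$ put
$k_s(x)=\frac s2e^{-s|x|}$, so that $\hat k_s(\lambda)=s^2/(\lambda^2+s^2)$.
Then $k_s\in A$, and $k_s*f\to f$ in $A$ as $s\to\infty$. Each $k_s$ is a linear
combination of $k_2$ and $k_2*k_s$. Hence, for a closed ideal $I$,
\begin{equation}\label{k2}
f*k_2\in I\quad\Longrightarrow\quad f\in I\,.
\end{equation}
This uses only (i) and (ii).

\subsection{The functions $W$ and $Q$}
The function
$$
u(z)=\log|W(z)|=\frac y\pi\int_\R\left[\frac1{|t-z|^2}-\frac1{t^2+1}\right]
\phi(t)\,dt\,,\qquad z=x+iy\,,
$$
is harmonic in $\C_+$, continuous up to the boundary, and equals $\phi$ on $\R$.
Put $q(y)=u(iy)=-y\sigma(y)$. Then $q(+0)=0$, and
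$$
\sigma(y)=\frac2\pi\int_0^\infty\left[\frac1{t^2+1}-\frac1{t^2+y^2}\right]
\phi(t)\,dt
$$
increases to $+\infty$ by (iii). Therefore
$Q(\lambda)=\sup_{y>0}y(\lambda-\sigma(y))$ is finite, convex, non-negative and
non-decreasing, and $Q(\lambda)/\lambda\to\infty$ as $\lambda\to+\infty$. For
large $\lambda$ the supremum is attained at a point $y_\lambda$, and
$y_\lambda\to\infty$.

\begin{lemma}\label{LW}
We have
\begin{equation}\label{uq}
q(y)\le u(x+iy)\le q(y)+\phi(x)\,.
\end{equation}
For any $K>1$ and $\eps>0$,
\begin{equation}\label{rapid}
Q(\lambda+\eps)\ge KQ(\lambda)\,,\qquad\lambda\ge\lambda_0(K,\eps)\,.
\end{equation}
\end{lemma}

\pf Let $p_y(t)=y/(\pi(t^2+y^2))$. Since $u$ is even in $x$, we may take $x>0$.
The difference $u(x+iy)-q(y)=\int[p_y(t-x)-p_y(t)]\phi(t)\,dt$ can be written
in two ways:
$$
\int_\R p_y(t)[\phi(t+x)-\phi(t)]\,dt=
\int_{x/2}^\infty[p_y(t-x)-p_y(t)]\,[\phi(t)-\phi(x-t)]\,dt\,.
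$$
By (i), the left side is at most $\phi(x)$, and the right side is non-negative.
This proves (\ref{uq}).

Let $Y=Ky$. Since $\phi(t)\le\phi(Y)\max(1,t/Y)$,
$$
\sigma(Y)-\sigma(y)\le\frac2\pi\,\phi(Y)\left[\int_0^Y\frac{dt}{t^2+y^2}
+\int_Y^\infty\frac{Y\,dt}{t^3}\right]\le\frac{2\phi(Ky)}y\,.
$$
This tends to zero as $y\to\infty$. So, with $y=y_\lambda$ and $\lambda$ large,
$$
Q(\lambda+\eps)\ge Ky\,(\lambda+\eps-\sigma(Ky))\ge Ky\,(\lambda-\sigma(y))
=KQ(\lambda)\,.\qquad\Box
$$

\subsection{The ideals $I^\pm_\alpha$}
The next lemma, of Paley--Wiener type, identifies $I^+_\alpha$ with a weighted
Hardy space. Translation invariant subspaces of this form go back to Domar
\cite{Domar81}, \cite{Domar83}.

\begin{lemma}\label{LPW}
Let $f\in A$ and $\alpha\in\R$. Then $f\in I^+_\alpha$ if and only if
$e^{-i\alpha x}f(x)W(x)$ belongs to $H^1(\C_+)$. In this case
\begin{equation}\label{unif}
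|\hat f(\lambda)|\le\|f\|\,e^{-Q(\lambda+\alpha)}\,,\qquad\lambda\in\R\,.
\end{equation}
\end{lemma}

\pf Suppose that $H=e^{-i\alpha x}fW\in H^1$. By (\ref{uq}), $1/W$ is bounded in
every strip $0<\im z<y$. Moving the line of integration, we get
$$
|\hat f(\lambda)|=\left|\int_{\R+iy}\frac{H(z)e^{i(\lambda+\alpha)z}}{W(z)}\,dz
\right|\le\|f\|\,e^{-(\lambda+\alpha)y-q(y)}\,.
$$
Optimizing in $y$ gives (\ref{unif}).

Conversely, let $f\in I^+_\alpha$, and put $f_s=k_s*f$. Then $f_sw$ is bounded
and integrable on $\R$. Since
$|\hat f(\lambda)|e^{\lambda y}\le Ce^{-\alpha y-q(y)}$, the formula
$$
f_s(z)=\frac1{2\pi}\int_\R\hat k_s(\lambda)\hat f(\lambda)e^{-i\lambda z}\,d\lambda
$$
extends $f_s$ analytically to $\C_+$, continuously up to the boundary, with
$|f_s(z)|\le C_se^{-\alpha y-q(y)}$. By (\ref{uq}), the function
$H_s=e^{-i\alpha z}f_sW$ satisfies $|H_s(z)|\le C_se^{\phi(x)}$, and it is
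bounded on $\R$. The Phragm\'en--Lindel\"of principle in the two quadrants shows
that $H_s$ is bounded. Its boundary values are integrable, so $H_s\in H^1$. It
remains to let $s\to\infty$. $\Box$

\begin{cor}\label{Cstd}
For real $\alpha$, the set $I^+_\alpha$ is a non-zero closed ideal, and
$$
e^{itx}I^+_\alpha=I^+_{\alpha+t}\,,\qquad
\bigcap_{\gamma<\alpha}I^+_\gamma=I^+_\alpha\,,\qquad
\bigcap_{\gamma\in\R}I^+_\gamma=\{0\}\,.
$$
The ideals $I^+_\alpha$ strictly decrease, and none of them contains an ideal
$I^-_\beta$. The symmetric statements hold for $I^-_\beta$. Every
$I_{\alpha,\beta}$ has empty hull.
\end{cor}

\pf The first sentence follows from the definition, Lemma~\ref{LPW} and
(\ref{unif}). If $I^+_\alpha=I^+_{\alpha+t}$ with $t>0$, then
$I^+_\alpha=I^+_{\alpha+nt}$ for all $n$, and $I^+_\alpha$ would be zero. If
$I^-_\beta\subset I^+_\alpha$, then
$I^-_\beta\subset e^{itx}I^-_\beta\subset I^+_{\alpha+t}$ for all $t>0$, and
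$I^-_\beta$ would be zero.

Suppose that $\lambda_0\in Z(I^+_\alpha)$, and let $f\in I^+_\alpha$. Since
$e^{itx}f\in I^+_\alpha$ for $t\ge0$, the function $\hat f$ vanishes on
$[\lambda_0,\infty)$. Then $f$ lies in all $I^+_\gamma$, so $f=0$, which is
absurd. Thus $I^+_\alpha$ and $I^-_\beta$ have empty hulls, and so does
$I_{\alpha,\beta}\supset I^+_\alpha*I^-_\beta$. $\Box$

\subsection{The resolvent}
For non-real $\mu$ define $r_\mu\in A$ by $\hat r_\mu(\lambda)=1/(\lambda-\mu)$.
That is, $r_\mu(x)=ie^{-i\mu x}\mathbf 1_{x<0}$ for $\im\mu>0$, and
$r_\mu(x)=-ie^{-i\mu x}\mathbf 1_{x>0}$ for $\im\mu<0$. Then
\begin{equation}\label{rnorm}
\|r_\mu\|=\int_0^\infty e^{\phi(x)-hx}\,dx\,,\qquad h=|\im\mu|\,.
\end{equation}
We have $r_\mu-r_\nu=(\mu-\nu)\,r_\mu*r_\nu$, and
\begin{equation}\label{shift}
\tau_tr_\mu=e^{i\mu t}r_\mu+s_{t,\mu}\,,
\end{equation}
where $s_{t,\mu}(x)=i\,({\rm sign}\,t)\,e^{i\mu(t-x)}$ for $x$ between $0$ and
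$t$, and $s_{t,\mu}(x)=0$ elsewhere. Note that $s_{t,\mu}$ is entire in $\mu$
and bounded in horizontal strips.

Let $I\ne A$ be a closed ideal, and let $[f]$ be the class of $f$ in $A/I$.
Translations act on $A/I$, with $\|\tau_t\|\le w(t)$. Put $R(\mu)=[r_\mu]$. In
the unitization of $A/I$, the spectrum of $R(i)$ consists of $0$ and the points
$1/(\lambda-i)$, $\lambda\in Z(I)$. Hence the identity
$$
R(\mu)=R(i)\bigl(1-(\mu-i)R(i)\bigr)^{-1}
$$
continues $R$ analytically to $\C\setminus Z(I)$. The relation
$\tau_tR(\mu)=e^{i\mu t}R(\mu)+[s_{t,\mu}]$ persists there. By (\ref{rnorm}), $R$
is bounded for $|\im\mu|\ge1$.

\subsection{A minimum modulus estimate}
We use Hall's lemma \cite[Chapter~12]{Duren} in the following form. {\em Let
$E\subset\C_+$ be compact, and let $E^*=\{|z|:\ z\in E\}$. Then the harmonic
measure of $E$ at $i$ in $\C_+\setminus E$ is at least a positive numerical
constant times the harmonic measure of $E^*$ at $i$ in $\C_+$.}

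\begin{lemma}\label{LHall}
There is a numerical constant $c_0\in(0,1)$ with the following property. Let $F$
be analytic in the strip $|\im\mu|<a$, with $|F|\le1$. Let $0<\delta<1$, and let
$|F(\lambda)|>\delta^{c_0}$ at a real point $\lambda$. Then there is
$\xi\in[\lambda,\lambda+a]$ such that $|F(\xi+i\eta)|\ge\delta$ for all
$|\eta|<a$.
\end{lemma}

\pf The map $z=i\exp\{\pi(\mu-\lambda)/(2a)\}$ takes the strip onto $\C_+$, the
point $\lambda$ to $i$, and vertical segments to semicircles. If the conclusion
fails, then the open set $\{|F|<\delta\}$ meets every semicircle $|z|=r$,
$1\le r\le2$. So it contains a finite union $E$ of closed radial segments with
$E^*\supset[1,2]$. Hall's lemma and the two constants theorem give
$|F(\lambda)|\le\delta^{c_0}$. $\Box$

\section{Proof of Theorem~\ref{T1}}

Throughout this section, $I\ne A$ is a closed ideal and $R$ is its resolvent.

\subsection{The truncated Fourier transform}
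The function $m(a)=\max_{t\ge0}[\phi(t)-at]$ is continuous and non-increasing on
$(0,\infty)$, and $m(+0)=\infty$. Given a large $V$, choose $a$ with $m(a)=V$,
and a point $N$ where the maximum is attained. Then $a\to0$ as $V\to\infty$, and
$$
\phi(N)-aN=V\,,\qquad\phi'\ge a\quad\mbox{a.e. on }(0,N)\,.
$$
Fix $f\in I$ with $\|f\|\le1$, and put
$$
F(\mu)=\int_{-N}^Nf(t)e^{i\mu t}\,dt\,.
$$
Since $\phi(t)\ge a|t|$ on $[-N,N]$, and $\phi(N)\ge V$, we have
\begin{equation}\label{F}
|F(\mu)|\le1\quad\mbox{for }|\im\mu|\le a\,,\qquad
|F-\hat f\,|\le e^{-V}\quad\mbox{on }\R\,.
\end{equation}
Outside this strip, (\ref{rnorm}) gives
\begin{equation}\label{outside}
\|R(\mu)\|\le\frac{e^V}{|\im\mu|-a}\,,\qquad|\im\mu|>a\,.
\end{equation}
Inside the strip we estimate $R$ in terms of the function
$$
P(h)=2\int_\R|f(t)|\,w(t)\left\{\bigl|\phi'(|t|)-h\bigr|^{-1/2}+h^{-1/2}\right\}dt\,.
$$
It may be infinite for some $h$, but by Fubini's theorem
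\begin{equation}\label{P}
\int_0^rP(h)\,dh\le10\sqrt r\,,\qquad r>0\,.
\end{equation}

\begin{lemma}\label{Lkey}
For $0<|\im\mu|<a$,
$$
\bigl(|F(\mu)|-e^{-V}\bigr)\,\|R(\mu)\|^{1/2}\le P(|\im\mu|)\,.
$$
\end{lemma}

\pf Put $h=|\im\mu|$ and $\rho=\|R(\mu)\|$. We may assume that $\rho>0$ and
$P(h)<\infty$. Then $f=0$ a.e.\ on the set where $\phi'(|t|)=h$. Since
$f*r_\mu\in I$,
\begin{equation}\label{zero}
\int_\R f(t)\,\tau_tR(\mu)\,dt=0\,.
\end{equation}
Write $p=\phi'(|t|)$. We distinguish three cases.

\smallskip\noindent 1. {\em Let $p>h$.} By concavity,
$\phi(x)\le\phi(t)-p(|t|-x)$ for $0\le x\le|t|$. Hence $|e^{i\mu t}|\le w(t)$,
and
$$
\|s_{t,\mu}\|\le\int_0^{|t|}e^{h(|t|-x)+\phi(x)}\,dx\le\frac{w(t)}{p-h}\,.
$$

\noindent 2. {\em Let $p<h$ and $t\im\mu>0$.} Then $|e^{i\mu t}|\le1$, and
$$
\|s_{t,\mu}\|\le\int_0^{|t|}e^{-h(|t|-x)+\phi(x)}\,dx\le\frac{w(t)}h\,.
$$

\noindent 3. {\em Let $p<h$ and $t\im\mu<0$.} Now $\tau_tr_\mu$ is supported on
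the half-line that starts at $t$ and does not contain the origin. By concavity,
$$
\|\tau_tr_\mu\|=\int_0^\infty e^{\phi(|t|+x)-hx}\,dx\le\frac{w(t)}{h-p}\,.
$$

Let $E$ be the set of those $t$ that fall under case 1 or case 2, and put
$$
D_t=\tau_tR(\mu)-\mathbf 1_E(t)\,e^{i\mu t}R(\mu)\,.
$$
By (\ref{shift}), in all three cases
$\|D_t\|\le w(t)\max\{|p-h|^{-1},h^{-1}\}$. We also have the trivial bound
$\|D_t\|\le2\rho\,w(t)$. Taking the geometric mean of these two bounds and using
(\ref{zero}), we get
$$
\left|\int_Ef(t)e^{i\mu t}\,dt\right|\rho\le\int_\R|f(t)|\,\|D_t\|\,dt
\le\rho^{1/2}P(h)\,.
$$

Almost every point of $[-N,N]$ falls under case 1, since $h<a$. It remains to
check that $|e^{i\mu t}|\le e^{-V}w(t)$ for $t\in E$, $|t|>N$. In case 2 this
follows from $\phi(t)\ge V$. In case 1 the function $\phi(x)-hx$ increases on
$[0,|t|]$, so that $\phi(t)-h|t|\ge\phi(N)-hN\ge V$. Thus the integral over $E$
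differs from $F(\mu)$ by at most $e^{-V}$. $\Box$

\subsection{The upper bound for $\hat f$}
In Sections~4.2--4.4 we assume that $Z(I)$ is empty. Then $R$ is entire and
bounded in vertical strips. Put
$$
M(\xi)=\sup_{\eta\in\R}\,\log\|R(\xi+i\eta)\|\,.
$$

\begin{lemma}\label{Ldual}
There is a numerical constant $c>0$ with the following property. For each
$\eps\in(0,1)$ there is $M_0=M_0(\eps,I)$ such that
$$
|\hat f(\lambda)|\le e^{-cM(\lambda-\eps)}
$$
whenever $f\in I$, $\|f\|\le1$, $\lambda>1$, and $M(\lambda-\eps)\ge M_0$.
\end{lemma}

\pf Take $c=c_0/8$, and use the construction of Section~4.1 with
$V=\frac14M(\lambda-\eps)$. We may assume that $V$ is large, so that $a<1$.

Suppose that $|\hat f(\lambda)|>e^{-c_0V/2}$. Then
$|F(\lambda)|>(2e^{-V})^{c_0}$ by (\ref{F}). Lemma~\ref{LHall} gives a point
$\xi\ge\lambda$ such that $|F(\xi+i\eta)|\ge2e^{-V}$ for $|\eta|<a$. By
Lemma~\ref{Lkey},
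$$
\|R(\xi+i\eta)\|^{1/2}\le e^VP(|\eta|)\,,\qquad0<|\eta|<a\,.
$$
Together with (\ref{outside}) and (\ref{P}), this yields
$$
\int_{-1}^1\|R(\xi+i\eta)\|^{1/2}\,d\eta\le24\,e^V\,.
$$

The function $\|R\|^{1/2}$ is subharmonic and bounded in the strip
$0\le\re\mu\le\xi$. On the imaginary axis, and for $|\im\mu|\ge1$, it does not
exceed a constant $C$ that depends only on $I$. So in this strip it is at most
$C$ plus the Poisson integral, for the half-plane $\re\mu<\xi$, of its values on
the segment $[\xi-i,\xi+i]$. On the line $\re\mu=\lambda-\eps$ the Poisson kernel
does not exceed $1/(\pi\eps)$. Therefore
$$
e^{2V}=e^{M(\lambda-\eps)/2}\le C+\frac{24\,e^V}{\pi\eps}\,,
$$
which is false for large $V$. $\Box$

\subsection{Analytic continuation of the translations}
Let $\Gamma_\xi$ be the positively oriented boundary of the half-strip
$\{\re\mu>\xi,\ |\im\mu|<1\}$. Put
$$
b_+(z)=-\frac1{2\pi i}\int_{\Gamma_\xi}e^{i\mu z}\,\hat k_2(\mu)R(\mu)\,d\mu\,,
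\qquad\im z\ge0\,.
$$
This function takes values in $A/I$, is analytic in $\C_+$ and continuous up to
the boundary. It does not depend on $\xi$, because $R$ is entire. Define
$b_-(z)$ for $\im z\le0$ in the same way, using the left half-strip.

For real $x$, the integral of
$-\frac1{2\pi i}e^{i\mu x}\hat k_2(\mu)r_\mu$ over the boundary of the whole
strip converges in $A$. By Cauchy's formula, its Fourier transform is
$e^{i\lambda x}\hat k_2(\lambda)$. Hence
\begin{equation}\label{split}
b_+(x)+b_-(x)=[\tau_xk_2]\,,\qquad x\in\R\,.
\end{equation}
By Cauchy's theorem, the integral of $e^{i\mu z}\hat k_2(\mu)s_{t,\mu}$ over
$\Gamma_\xi$ vanishes. So (\ref{shift}) gives $\tau_tb_+(z)=b_+(z+t)$, and
\begin{equation}\label{bx}
\|b_+(x+iy)\|\le w(x)\,\|b_+(iy)\|\,.
\end{equation}
Estimating the defining integral directly, we also get
\begin{equation}\label{bM}
\|b_+(iy)\|\le Ce^{-\xi y}\max\bigl\{1,e^{M(\xi)}\bigr\}\,,
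\end{equation}
with $C$ independent of $\xi$ and $y$.

Now define
$$
\alpha=\liminf_{y\to\infty}\frac{\log\|b_+(iy)\|-q(y)}y\in[-\infty,\infty]\,.
$$
The next two lemmas show that this number bounds $I$ from both sides.

\begin{lemma}\label{Lup}
We have $\alpha<\infty$ and $I\subset I^+_\alpha$.
\end{lemma}

\pf Let $\gamma<\alpha$ be real. Then $\log\|b_+(iy)\|\ge q(y)+\gamma y$ for all
large $y$. Taking $y=y_{\xi+\gamma}$ in (\ref{bM}), we obtain
$$
M(\xi)\ge Q(\xi+\gamma)-C
$$
for all large $\xi$. Let $f\in I$, $\|f\|\le1$, and $0<\eps<1$. By
Lemma~\ref{Ldual} and (\ref{rapid}), for large $\lambda$,
$$
|\hat f(\lambda)|\le C_1e^{-cQ(\lambda+\gamma-\eps)}
\le C_1e^{-Q(\lambda+\gamma-2\eps)}\,.
$$
Since $Q$ is bounded on every left half-line, $f\in I^+_{\gamma-2\eps}$. Thus $I$
lies in every $I^+_\gamma$ with $\gamma<\alpha$. As $I\ne\{0\}$, the lemma
follows from Corollary~\ref{Cstd}. $\Box$

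\begin{lemma}\label{Llow}
If $f\in I^+_\alpha$, then $\int_\R f(x)\,b_+(x)\,dx=0$.
\end{lemma}

\pf Let $\gamma>\alpha$ be real, and let $C=1+\|b_+(0)\|$. The function
$$
v(z)=\log\|b_+(z)\|-u(z)-\gamma y-\log C
$$
is subharmonic in $\C_+$ and upper semicontinuous up to the boundary. By
(\ref{bx}) and (\ref{uq}), we have $v\le0$ on $\R$ and
$v(x+iy)\le v(iy)+\phi(x)$.

There are arbitrarily large $Y$ with $v(iY)\le0$. For such $Y$,
$$
v(x+iY)\le\phi(x)\le\phi(Y)\left(1+\frac{|x|}Y\right)\le2\phi(Y)\cosh\frac xY\,.
$$
In the strip $0<y<Y$ we have $v\le O(1+|x|)$. So the Phragm\'en--Lindel\"of
principle gives there the harmonic majorant
$$
v(x+iy)\le3\phi(Y)\cosh\frac xY\,\sin\frac yY\,.
$$
Let $Y\to\infty$. By (ii) we get $v\le0$, that is,
$\|b_+(z)\|\le Ce^{\gamma y}|W(z)|$ for every $\gamma>\alpha$.

If $\alpha=-\infty$, this means that $b_+=0$. Otherwise, for each functional
$\ell\in(A/I)^*$, the function $G(z)=\ell(b_+(z))e^{i\alpha z}/W(z)$ belongs to
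$H^\infty$. By Lemma~\ref{LPW}, $H=e^{-i\alpha x}fW$ belongs to $H^1$. Hence
$\int f\,\ell(b_+)\,dx=\int HG\,dx=0$. $\Box$

\subsection{Conclusion of the proof of Theorem~\ref{T1}}
The reflection $x\mapsto-x$ interchanges the roles of $b_+$ and $b_-$. So there
is also $\beta<\infty$ such that $I\subset I^-_\beta$, and $\int fb_-\,dx=0$ for
all $f\in I^-_\beta$. In particular, $I\subset I_{\alpha,\beta}$. If
$f\in I_{\alpha,\beta}$, then by (\ref{split})
$$
[f*k_2]=\int_\R f(x)\,\bigl(b_+(x)+b_-(x)\bigr)\,dx=0\,,
$$
and $f\in I$ by (\ref{k2}). Thus $I=I_{\alpha,\beta}$. Conversely, every
$I_{\alpha,\beta}$ is a closed ideal with empty hull, by Corollary~\ref{Cstd}.

To prove that the pair $(\alpha,\beta)$ is unique, it suffices by symmetry to
exclude an inclusion $I_{\alpha,\beta}\subset I^+_\gamma$ with $\gamma>\alpha$.
The ideal $I^+_\gamma+I^-_\beta$ has empty hull. By Corollary~\ref{Cstd}, it lies
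in no $I^\pm_\delta$ with real $\delta$. So it is dense in $A$, by what we have
just proved. The inclusion in question would give
$$
I^+_\alpha*(I^+_\gamma+I^-_\beta)\subset I^+_\gamma+I_{\alpha,\beta}
\subset I^+_\gamma\,,
$$
whence $I^+_\alpha\subset I^+_\gamma$. This contradicts Corollary~\ref{Cstd}.
$\Box$

\subsection{Proof of Lemma~\ref{Lloc}}
The ideal in question contains $I$, so we only have to consider the points of
$Z(I)$. After multiplication by a character, we may assume that the point is
$0$. Let $n=d(0)$, and choose $f\in I$, $\|f\|\le1$, such that $\hat f$ has a
zero of order exactly $n$ at $0$. Then $0$ is an isolated point of $Z(I)$.

First we show that $R$ has a pole at $0$. For small $r$, use Section~4.1 with
$V=2(n+1)\log(1/r)$. Since $m(4r)\ge\phi(1/r)-4>V$, we have $a>4r$. So
$e^{|t\im\mu|}\le w(t)^{1/2}$ for $|t|\le N$ and $|\mu|\le2r$. Also
$|t|^j\le Cw(t)^{1/2}$ for $j\le n+1$. It follows that
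$$
F^{(j)}(0)=\hat f^{(j)}(0)+O(e^{-V/2})\,,\qquad j\le n\,,
$$
and, by Taylor's formula,
$$
F(\mu)=\frac{\hat f^{(n)}(0)}{n!}\,\mu^n+O(r^{n+1})\,,\qquad|\mu|\le2r\,.
$$
Lemma~\ref{Lkey} now gives $\|R(\mu)\|^{1/2}\le Cr^{-n}P(|\im\mu|)$ for non-real
$\mu$ with $r/2\le|\mu|\le2r$. Averaging over discs of radius $r/2$ and using
(\ref{P}), we get $\|R(\mu)\|^{1/2}\le Cr^{-n-1/2}$ for $|\mu|=r$. Hence $R$ has
a pole at $0$, say of order $l$.

Put $e_j=-\frac1{2\pi i}\oint\mu^jR(\mu)\,d\mu$, the integral being taken over a
small circle around $0$. By the resolvent identity, $e_ie_j=e_{i+j}$. Since
$e_{l-1}\ne0$ and $e_l=0$, the elements $e_0,\dots,e_{l-1}$ are linearly
independent. The resolvent identity also gives
$$
e_0\,[g]=\sum_{j<l}\frac{\hat g^{(j)}(0)}{j!}\,e_j
$$
for $g=r_\nu$. The functions $r_\nu$ span $A$, by uniqueness for the Laplace
transform, so this formula holds for all $g\in A$. Taking $g=f$, we see that
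$l\le n$. Taking $g=f_1$, we get $e_0[f_1]=0$. Thus any representative $h$ of
$e_0$ satisfies $h*f_1\in I$ and $\hat h(0)=1$. $\Box$

\section{Proof of Theorem~\ref{T2}}

We may assume that $\psi(t)\ge t/\log t$ for large $t$, so that (iii) will be
automatic. We construct $\phi$, $f$, and a bounded functional that annihilates
the translates of $f$.

\subsection{The weight and the function}
Put $\eps_j=2^{-j}$ for $j\ge0$. The numbers $t_1,t_2,\dots$ will be chosen
successively. We require in any case that $T_j=\eps_jt_j$ increase, and that
\begin{equation}\label{tj}
10^je^{-T_j}\le4^{-j}\,,\qquad\psi(x)\le\eps_jx\quad\mbox{for }x\ge T_j\,.
\end{equation}
Let $\phi_0(x)=|x|$, and for $j\ge1$ let
\begin{equation}\label{phij}
\phi_j(x)=\min_{n\in\mathbb Z_+}\,\bigl[\,nT_j+\phi_{j-1}\bigl((|x|-nt_j)^+\bigr)\bigr]\,.
\end{equation}
By induction, $\phi_j$ is $1$-Lipschitz and satisfies (i), and
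$$
\eps_j|x|\le\phi_j(x)\le\eps_j|x|+T_j\,,\qquad\phi_j(t_j)\le T_j\,.
$$
Moreover, $\phi_j\le\phi_{j-1}$, with equality on $[-T_j,T_j]$. Hence
$\phi=\lim\phi_j$ satisfies (i) and (ii). On $[T_j,T_{j+1}]$ we have
$\phi(x)=\phi_j(x)\ge\eps_jx\ge\psi(x)$.

Let $\kappa_s(x)=e^{-s|x|}/(2s)$, so that
$\hat\kappa_s(\lambda)=(\lambda^2+s^2)^{-1}$. Put
$$
v_0=\kappa_2\,,\qquad v_j=-10^je^{-T_j}\,\tau_{t_j}\kappa_{10^j}\quad(j\ge1)\,,
\qquad f_j=v_0+\dots+v_j\,.
$$
Since $\phi_j(x+t_j)\le T_j+|x|$,
\begin{equation}\label{vj}
\int_\R|v_j|\,e^{\phi_j}\,dx\le2\cdot10^{-j}\,,\qquad j\ge0\,.
\end{equation}
So $f=\sum v_j$ belongs to $A_\phi$. By (\ref{tj}), for real $\lambda$,
$$
\bigl|(\lambda^2+4)\hat f(\lambda)-1\bigr|\le\sum_{j\ge1}4^{-j}=\frac13\,,
$$
as required.

\subsection{The complex zeros of $\hat f_j$}
In the half-strip
$$
\Pi_j=\{\re\mu>10^{j+1},\ -\eps_j<\im\mu<0\}
$$
consider the analytic function
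$$
c_j(\mu)=10^{-j-1}\,(\mu^2+100^{j+1})\,\hat f_j(\mu)\,.
$$
It does not depend on $t_{j+1}$, and it does not vanish identically. For
$\mu\in\Pi_j$ and $1\le n\le j$ we have $|e^{i\mu t_n-T_n}|\le1$. Therefore
$|\hat f_j(\mu)|\le(1+10+\dots+10^j)(\re\mu)^{-2}$. Also
$|\mu^2+100^{j+1}|\le3(\re\mu)^2$. Hence $|c_j|\le1/3$ in $\Pi_j$.

The equation $\hat f_{j+1}(\mu)=0$ reads
\begin{equation}\label{eq}
e^{i\mu t}=e^{\eps_{j+1}t}\,c_j(\mu)\,,\qquad t=t_{j+1}\,.
\end{equation}
Let $\Lambda_j$ be the set of points $\nu$ with $\im\nu=-\eps_{j+1}$,
$\re\nu>10^{j+2}$ and $c_j(\nu)\ne0$.

\begin{lemma}\label{Lzeros}
Let $\nu\in\Lambda_j$. For all large $t$, equation (\ref{eq}) has a solution
$\nu(t)\in\Pi_j\cap\Pi_{j+1}$, and $\nu(t)\to\nu$ as $t\to\infty$.
\end{lemma}

\pf Fix a branch of $\log c_j$ near $\nu$, and choose
$\xi_t\in\frac{2\pi}t\mathbb Z$ nearest to $\re\nu$. For large $t$, the map
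$$
\mu\mapsto\xi_t-i\eps_{j+1}-\frac it\log c_j(\mu)
$$
is a contraction of a small closed disc around $\nu$. Its fixed point solves
(\ref{eq}) and equals $\nu+O(1/t)$. The imaginary part of the fixed point
exceeds $-\eps_{j+1}$, because $|c_j|<1$. $\Box$

\subsection{The annihilating functional}
Call a function {\em $j$-admissible} if it is a finite linear combination of
exponentials $e^{i\mu x}$ with $\mu\in\Pi_j$ and $\hat f_j(\mu)=0$. Such a
function annihilates all translates of $f_j$.

\begin{lemma}\label{Lstep}
Let $g_j$ be $j$-admissible, with $|g_j(x)|\le Ke^{\phi_j(x^+)}$ for some $K>0$,
and let $\delta>0$. If $t_{j+1}$ is large enough, then there is a
$(j+1)$-admissible function $g_{j+1}$ such that
$$
|g_{j+1}(x)-g_j(x)|\le\delta e^{\eps_jx^+}\,,\qquad
|g_{j+1}(x)|\le(K+\delta)\,e^{\phi_{j+1}(x^+)}\,.
$$
\end{lemma}

\pf Let $X$ be the Banach space of functions $G(n,x)$ on $\mathbb Z_+\times\R$
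with the norm $\sup|G(n,x)|e^{-\eps_jx^+}$. For $\mu\in\Pi_j$ put
$$
\chi_\mu(n,x)=c_j(\mu)^n\,e^{i\mu x}\,,
$$
where $0^0=1$. The map $\mu\mapsto\chi_\mu$ is bounded by $1$ in norm and is
pointwise analytic, so it is analytic with values in $X$. By the Hahn--Banach
theorem and the uniqueness theorem, every $\chi_\mu$ lies in the closed span of
the functions $\chi_\nu$, $\nu\in\Lambda_j$.

The function $c_j$ vanishes at the frequencies of $g_j$. So the function $G_0$
defined by $G_0(0,x)=g_j(x)$ and $G_0(n,x)=0$ for $n\ge1$ is a linear combination
of the $\chi_\mu$. Choose a finite sum $\sum a_l\chi_{\nu_l}$, with
$\nu_l\in\Lambda_j$, at a distance less than $\delta$ from $G_0$. By
Lemma~\ref{Lzeros}, for large $t=t_{j+1}$ the sum $G=\sum a_l\chi_{\nu_l(t)}$
still satisfies $\|G-G_0\|_X<\delta$.

Put $g_{j+1}(x)=G(0,x)$. This function is $(j+1)$-admissible, and the first
estimate holds. By (\ref{eq}),
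$$
g_{j+1}(x)=e^{nT_{j+1}}\,G(n,x-nt)\,,\qquad n\ge0\,.
$$
Since $\phi_j(x)\ge\eps_j|x|$, it follows that, for every $n\ge0$,
$$
|g_{j+1}(x)|\le(K+\delta)\exp\bigl\{nT_{j+1}+\phi_j\bigl((x-nt)^+\bigr)\bigr\}\,.
$$
Taking the minimum over $n$ and using (\ref{phij}), we get the second estimate.
$\Box$

\subsection{Conclusion of the proof of Theorem~\ref{T2}}
By Lemma~\ref{Lzeros} with $j=0$, we can choose $t_1$ so that $\hat f_1$ has a
zero $\mu\in\Pi_1$. Put $g_1(x)=e^{i\mu x}$. Then $g_1(0)=1$ and
$|g_1(x)|\le e^{\phi_1(x^+)}$. Now apply Lemma~\ref{Lstep} for $j=1,2,\dots$,
with $\delta=4^{-j}$, keeping (\ref{tj}). The functions $g_j$ converge locally
uniformly to a continuous function $g$, and
$$
|g(0)|\ge\frac23\,,\qquad|g_j|\le\frac43\,e^{\phi_j}\,,\qquad
|g|\le\frac43\,e^{\phi}\,.
$$
For every real $s$ and every $l$,
$$
\sum_{j\le l}\int_\R v_j(x)\,g_l(x+s)\,dx=0\,.
$$
For $j\le l$ we have $|g_l(x+s)|\le\frac43e^{|s|+\phi_j(x)}$. So by (\ref{vj})
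and dominated convergence we may let $l\to\infty$, and we obtain
$$
\int_\R f(x)\,g(x+s)\,dx=0\,,\qquad s\in\R\,.
$$
Thus $g$ defines a non-zero bounded functional on $A_\phi$ that annihilates all
translates of $f$. $\Box$

\end{document}
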